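\documentclass{amsart}
\usepackage{amssymb,mathtools}
\usepackage[shortlabels]{enumitem}
\usepackage[margin=1.3in]{geometry}
\usepackage{hyperref}

\newcommand{\E}{\mathbf{E}}
\renewcommand{\P}{\mathbf{P}}
\newcommand{\Q}{\mathbf{Q}}
\newcommand{\1}{\mathbf{1}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\NN}{\mathbb{N}}
\newcommand{\s}{\mathfrak{s}}
\newcommand{\Stab}{\mathsf{Stab}}
\newcommand{\critFE}{\rho_{\mathtt{FE}}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\wt}[1]{\langle #1\rangle}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{define}[thm]{Definition}
\numberwithin{equation}{section}

\begin{document}

\title{The critical state of activated random walk in high dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Activated random walk is expected to organize itself into a critical state that does not depend on how the system is driven or where it loses particles. The density conjecture, proved in one dimension by Hoffman, Johnson, and Junge, asserts this for a single statistic. Levine and Silvestri asked for it at the level of the entire local law. We show that in all sufficiently high dimensions, at every sleep rate, there is one measure $\pi$ that is the local limit of every sequence of stabilizations that eventually visits each site. In particular, the stationary distribution of the driven-dissipative model has an infinite-volume limit, the point-source model has a microscopic limit, and the two limits are equal. The measure $\pi$ is tail trivial and has the critical density. The proof rests on an exact decomposition of an avalanche along a loop-erased random walk.
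\end{abstract}

\maketitle
\setcounter{tocdepth}{2}
\tableofcontents

\section{Introduction}

Bak, Tang, and Wiesenfeld \cite{BTW} proposed that a system which is driven slowly and dissipates occasionally can reach a critical state on its own. The proposal explains something only if that state is insensitive to the details of the driving and the dissipation. Their original model, the abelian sandpile, retains a memory of its initial condition \cite{FLW}. \emph{Activated random walk} (ARW) is expected to have no such defect.

In ARW on $\ZZ^d$, each particle is active or sleeping. An active particle performs simple random walk at rate~$1$ and, when alone at its site, falls asleep at rate $\lambda\in(0,\infty)$. A sleeping particle wakes when another particle arrives. Started from an ergodic configuration of active particles with density $\rho$, the system fixates if $\rho<\critFE$ and stays active if $\rho>\critFE$, where $\critFE$ depends only on $d$ and $\lambda$ \cite{RSZ}.

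\subsection{From critical density to critical state}

The \emph{density conjecture} \cite{DMVZ} predicts that ARW in a box, with particles added in the bulk and lost at the boundary, settles at density $\critFE$. Hoffman, Johnson, and Junge \cite{HJJ} proved it for $d=1$. They also showed that the same density appears when many particles spread out from one site.

The density is only one statistic. The larger claim is that these experiments produce the same \emph{random configuration}. Levine and Silvestri \cite{LS} made it precise. They conjectured that the stationary distribution in a finite set has a limit as the set grows to $\ZZ^d$ (their Conjecture~13), and that the configuration left by a point source has a translation-invariant local limit (Conjectures~3 and~4). They then asked whether these limits coincide with each other and with the limit of the subcritical states (Question~14). We prove the three conjectures, and the equality of the first two limits, in high dimensions.

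\subsection{Main result}

Let $\sigma$ be a configuration of active particles on a finite set $V\subseteq\ZZ^d$. Run ARW, discarding particles that leave $V$, until all remaining particles sleep. The result is $\Stab_V(\sigma)\in\{0,\s\}^V$, where $\s$ denotes a sleeping particle. A site is \emph{visited} if it holds a particle at some time during this process. We write $V_n\to\ZZ^d$ if each site belongs to all but finitely many $V_n$. \emph{Local convergence} means convergence of the law on every finite set of sites.

\begin{thm}\label{thm:main}
Let $d\geq 2000$ and $\lambda\in(0,\infty)$. There is a probability measure $\pi$ on $\{0,\s\}^{\ZZ^d}$ with the following property. Let $V_n\to\ZZ^d$ be finite sets, and let $\sigma_n$ be a possibly random configuration of active particles on $V_n$. If for every $x\in\ZZ^d$
\begin{equation}\label{eq:hyp}
\P[\text{$x$ is visited when $\sigma_n$ is stabilized on $V_n$}]\to1,
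\end{equation}
then $\Stab_{V_n}(\sigma_n)$ converges locally to $\pi$.
\end{thm}

Nothing else is assumed about the shape of $V_n$ or the placement of the particles. The standard models are special cases.

\begin{cor}\label{cor:models}
For $d\geq2000$ and $\lambda\in(0,\infty)$, each of the following converges locally to $\pi$.
\begin{description}
\item[Driven-dissipative model] The stationary distribution $\pi_{V_n}$ of the Markov chain that repeatedly adds an active particle to $V_n$ and stabilizes, for any $V_n\to\ZZ^d$.
\item[Point-source model] The stabilization on $\ZZ^d$ of $n$ active particles at the origin.
\item[Fixed-energy model] The stabilization on $V_n\to\ZZ^d$ of any stationary ergodic configuration of active particles with finite density $\rho>\critFE$.
\end{description}
\end{cor}

\begin{thm}\label{thm:props}
The measure $\pi$ is invariant under the symmetries of $\ZZ^d$, is tail trivial, and has density $\critFE$. Adding an active particle to a sample of $\pi$ causes an almost surely finite avalanche, and the result again has law $\pi$.
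\end{thm}

The results have two limitations. First, the dimension is large. We have not tried to reduce the number $2000$, but the method needs independent avalanches to miss each other, so it says nothing about $d\leq4$. Second, we do not settle the approach to $\critFE$ from below \cite[Conjecture~9]{LS}. For Poisson initial conditions, Theorem~\ref{thm:main} shows that the final states converge to $\pi$ as $\rho\uparrow\critFE$ provided that the density of unvisited sites tends to zero. We do not prove that it does.

\subsection{Prior results}

For $d=1$, the density conjecture \cite{HJJ} was followed by a second proof \cite{For}, by the hockey-stick conjecture \cite{HJJ2}, and by cutoff \cite{HJJM}. Johnson, Junge, and Meisel \cite{JJM} showed that the density is close to $\critFE$ on subintervals of logarithmic length. The closest result to ours is due to Hoffman, Richey, and Son \cite{HRS}. They proved for the point-source model on $\ZZ$ that one-site marginals converge to $\critFE$ and that subsequential limits are shift invariant. We know of no published proof that the full local law converges in any dimension. On any finite set, Levine and Liang \cite{LL} proved that $\pi_V$ is the law of $\Stab_V(\1_V)$, where $\1_V$ has one active particle per site. We use this repeatedly.

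For the abelian sandpile, the infinite-volume limit was constructed by Athreya and J\'arai \cite{AJ} and J\'arai and Redig \cite{JR}, using the bijection with spanning trees. No such bijection is known for ARW, but several of our tools are adapted from that theory. Lemma~\ref{lem:dhar} is the analogue of Dhar's formula \cite{Dhar}. Lemma~\ref{lem:port} is modeled on the waves of Ivashkevich, Ktitarev, and Priezzhev \cite{IKP}, and iterating it gives the weights of Wilson's algorithm \cite{Wil}. Recurrent states of general abelian networks are studied in \cite{BL}. The use of two-sided instruction stacks comes from the extended odometers of \cite{HJJ}.

\subsection{Proof sketch}

Any sequence satisfying \eqref{eq:hyp} has a limit that is invariant under adding particles. We call such a limit a \emph{state}. Our plan is to turn the sites of a sphere of radius $R$ into sinks, one at a time. At the end, the inside of the sphere has law $\pi_{B_R}$, whatever state we started from. It is therefore enough to show that the new sinks barely change the law near the origin.

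A sink at $z$ affects the origin through avalanches that travel from $z$ to the origin. These have total weight given by the Green function, and the weights sum to about $\log R$ over the sphere. So we need cancellation.

\subsubsection*{Spines} Run an avalanche in depth-first order. Each toppling is then joined to the starting site by a self-avoiding path, its \emph{spine}. Seen from a typical toppling, the spine is exactly a loop-erased random walk, and its complement is again in a state (Section~\ref{sec:states}). As a first application, avalanches are finite (Section~\ref{sec:finite}).

\subsubsection*{Summation by parts} The effect of the sink on a local function $\varphi$ is a sum over spines of terms $\E[F\cdot(\varphi\circ T-\varphi)]$. Here $T$ adds a particle at the tip of the spine, and $F$ counts particles with weights that decay away from $z$. Since $T$ preserves the state on the complement of the spine, we can move the difference from $\varphi$ onto $F$. The hard part of $F$ counts particles waiting on the spine near $z$. These are determined by the history of the system.

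\subsubsection*{Wires} It remains to show that a change at the tip does not propagate back along the spine. With high probability the spine contains a straight segment whose recent instructions all point backward. Such a \emph{wire} blocks the propagation (Section~\ref{sec:wire}). This gains a factor $(\log R)^{-2}$, and Section~\ref{sec:universal} completes the proof.

\section{Odometers}

Throughout, $d\geq2000$. We write $|x|$ for the sup norm, $B(x,\rho)$ for the box of radius $\rho$ around $x$, and $B_\rho=B(0,\rho)$. Let $P$ be the kernel of simple random walk $X$, let $G_V$ be its Green function when killed outside $V$, and put $G=G_{\ZZ^d}$. Constants $c,C$ depend only on $d$ and $\lambda$ unless we say otherwise. We use the Harnack inequality and the standard estimates \cite{Law}
\begin{gather}
\sum_{t\geq s}P^t(x,y)\leq C(1+s+|x-y|^2)^{1-d/2},\qquad
\sum_wG(x,w)G(w,y)\leq C(1+|x-y|)^{4-d},\notag\\
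\P[\text{$X$ visits $B(x,\rho)$ more than $m$ times}]\leq Ce^{-cm/\rho^2}\qquad(\rho\geq1).\label{eq:occupation}
\end{gather}

\subsection{The sitewise construction}

In the sitewise construction \cite[Section~2.2]{Rol}, each site carries an i.i.d.\ list of jump and sleep instructions. The outcome depends only on the jumps and on whether a sleep instruction occurs between consecutive jumps. We therefore record \emph{arrows} and \emph{marks}. The arrow $\xi_x(k)$ is the neighbor to which the $k$th jump from $x$ leads. The mark $m_x(k)$ is the indicator of a sleep instruction between jumps $k$ and $k+1$. These are all independent, the arrows are uniform, and the marks are Bernoulli with mean $q=\lambda/(1+\lambda)$. A \emph{stack} is a list of arrows and marks indexed by $k\in\ZZ$. An \emph{i.i.d.\ stack} has the law just described at every index.

A \emph{point} $\omega$ on a finite set $V$ consists of particle counts $\eta\colon V\to\ZZ$ and a stack at each site. We require each neighbor to occur infinitely often among the arrows of positive index. We also require each stack to have a \emph{floor}: its marks lie in $\{0,1\}$ from some index on and equal $-\infty$ below that index. Site $x$ is \emph{stable} if $\eta(x)\leq m_x(0)$.

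\emph{Toppling} $x$ moves a particle from $x$ to $\xi_x(1)$, discarding it if it leaves $V$, and shifts the stack at $x$ by one. The toppling is \emph{legal} if $x$ is unstable. Topplings commute and can be undone, so each \emph{odometer} $u\in\ZZ^V$ acts on points. We call $u$ \emph{stabilizing} if it leaves every site stable.

\begin{lemma}\label{lem:lap}
Every point $\omega$ has a least stabilizing odometer $u_\omega$, which is nondecreasing in $\eta$. If $u_\omega\geq0$, then every maximal sequence of legal topplings has odometer $u_\omega$.
\end{lemma}
\begin{proof}
Legal topplings cannot continue forever. Otherwise some site, and hence each of its neighbors in $V$, would topple infinitely often. Infinitely many particles would then be discarded, although legal topplings keep $\eta$ bounded below. So stabilizing odometers exist, and the floors bound them from below.

Suppose $u$ and $u'$ are stabilizing and $u(x)\leq u'(x)$. Under $u\wedge u'$, site $x$ is at the same position in its stack as under $u$ and has received no more particles. Thus $u\wedge u'$ is stabilizing, and there is a least stabilizing odometer. It is monotone because removing particles preserves stability. Finally, a legal sequence cannot exceed $u_\omega\geq0$, since the first site to do so would have been stable.
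\end{proof}

Call $\omega$ \emph{recurrent} if $u_\omega=0$. Equivalently, $\omega$ is stable and no nonzero $u\leq0$ is stabilizing. Each orbit contains exactly one recurrent point. Recurrence does not depend on stack entries of positive index. It is preserved by restriction to a subset, because untoppling the subset only removes particles from the other sites.

For recurrent $\omega$, let $T_x\omega$ be the recurrent point in the orbit of $\omega+\delta_x$. The maps $T_x$ are commuting bijections, and we write $T^\sigma=\prod_xT_x^{\sigma(x)}$. The \emph{avalanche} of a configuration $\sigma\geq0$ is the odometer $a_\sigma=u_{\omega+\sigma}\geq0$. We put $a_x=a_{\delta_x}$.

To run ARW from an active configuration $\sigma$, take $\eta=\sigma$ and i.i.d.\ stacks with floors at $0$. Let $[\sigma]$ be the recurrent point in this orbit. Its particle counts are $\Stab_V(\sigma)$, with $1$ read as $\s$, and $T_x[\sigma]=[\sigma+\delta_x]$.

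\subsection{Adding one particle}

The next lemma is in the spirit of the comparisons in \cite{For,LL}.

\begin{lemma}\label{lem:add}
Let $\sigma$ be an active configuration on a finite set $V$, and let $x\in V$.
\begin{enumerate}[(a)]
\item The avalanche of $\delta_x$ from $[\sigma]$ satisfies $\E a_x(y)\leq G_V(x,y)$. On average, $\Stab_V(\sigma+\delta_x)$ has at least as many particles as $\Stab_V(\sigma)$.
\item Let $Y$ be a uniform neighbor of $x$. The total variation distance between $\Stab_V(\sigma+\delta_x)$ and $\Stab_V(\sigma+\delta_Y)$ is at most the probability that $\sigma$ does not visit $x$.
\end{enumerate}
\end{lemma}
\begin{proof}
For (a), first move the extra particle along the arrows until it leaves $V$. The remaining stacks are i.i.d., and we use them to stabilize $\sigma$. This gives a stabilizing odometer for $\sigma+\delta_x$ whose mean exceeds that of $\sigma$ by $G_V(x,\cdot)$. The least stabilizing odometer is no larger and discards no more particles.

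For (b), hold the extra particle aside and stabilize $\sigma$ until a particle is at $x$. The stack at $x$ has not yet been read. If we now put the extra particle at $x$, we may legally topple $x$ once. This sends a particle to a uniform neighbor and leaves fresh instructions at $x$, which has the same effect in law as putting the extra particle at $Y$.
\end{proof}

\begin{lemma}\label{lem:insensitive}
Assume \eqref{eq:hyp}. For every finite active configuration $f$ and finite set $A$, the laws of $\Stab_{V_n}(\sigma_n+f)$ and $\Stab_{V_n}(\sigma_n)$ on $A$ differ by $o(1)$.
\end{lemma}
\begin{proof}
Adding particles preserves \eqref{eq:hyp}, so we may take $f=\delta_x$. For fixed $t$, Lemma~\ref{lem:add}(b) lets us move the extra particle by $t$ random walk steps at cost $o(1)$. By Lemma~\ref{lem:add}(a), it then changes the configuration on $A$ with probability at most $C\sum_{y\in A}\E G(X_t,y)$. This tends to zero as $t\to\infty$.
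\end{proof}

\section{States}\label{sec:states}

\subsection{Passing to the limit}

We must take limits before we know that an avalanche is determined by nearby sites. An ultraproduct allows this. Fix $V_n\to\ZZ^d$ and a free ultrafilter $\mathcal U$ on $\NN$. For cofinite $V\subseteq\ZZ^d$, let $\Omega_V$ be the ultraproduct of the sets of recurrent points on $V\cap V_n$. Give it the $\sigma$-field generated by ultraproducts of measurable sets. The one fact we need is Loeb's theorem \cite{Loeb}: for probability measures $\mu_n$, the formula $\mu(\prod_{\mathcal U}E_n)=\lim_{\mathcal U}\mu_n(E_n)$ extends to a countably additive probability measure.

The operations of the previous section act coordinatewise on $\Omega_V$, and their deterministic properties persist. Integer quantities are read as limits along $\mathcal U$, with values in $\ZZ\cup\{\pm\infty\}$. Sites and stack indices always mean ordinary elements of $\ZZ^d$ and $\ZZ$. An avalanche is \emph{finite} if its total number of topplings is finite.

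\begin{define}
A \emph{state} on $V$ is a probability measure $\mu$ on $\Omega_V$ such that for all $x,y\in V$:
\begin{enumerate}[(S1)]
\item $\eta(x)\in\{0,1\}$ almost surely;
\item for $k\geq1$, each of $\xi_x(k)$ and $m_x(k)$ has its usual law and is independent of the rest of the point;
\item $T_x$ preserves $\mu$;
\item $\E a_x(y)\leq C_\mu G(x,y)$ for some constant $C_\mu$.
\end{enumerate}
\end{define}

\begin{lemma}\label{lem:limit}
Assume \eqref{eq:hyp}. There is a state on $\ZZ^d$ under which the law of $\eta$ is the limit along $\mathcal U$ of the laws of $\Stab_{V_n}(\sigma_n)$.
\end{lemma}
\begin{proof}
Let $f_n$ be uniform on $\{0,\dots,M_n\}^{B_{M_n}}$. By Lemma~\ref{lem:insensitive}, we can let $M_n\to\infty$ so slowly that adding $f_n$ changes local laws by $o(1)$. Apply Loeb's theorem to the laws of $[\sigma_n+f_n]$. Property (S1) is clear, and (S2) holds because stabilization does not read the entries in question. Applying $T_x$ changes the $n$th law by at most $1/(M_n+1)$ in total variation, which gives (S3). Lemma~\ref{lem:add}(a) gives (S4).
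\end{proof}

\begin{lemma}\label{lem:dhar}
In any state on $V$, we have $\E a_x(y)=G_V(x,y)$, and $a_{L\delta_x}(y)/L\to G_V(x,y)$ almost surely as $L\to\infty$.
\end{lemma}
\begin{proof}
The change in $\eta(y)$ under $T_x$ has mean zero. It equals $\1\{x=y\}-a_x(y)$ plus the number of arrows to $y$ that the avalanche uses. Whether the avalanche uses a given arrow does not depend on that arrow. By (S2), the function $h=\E a_x$ therefore solves $h=\delta_x+Ph$ on $V$. It vanishes off $V$ and at infinity, so $h=G_V(x,\cdot)$.

By the ergodic theorem, $a_{L\delta_x}/L$ converges almost surely to a limit with mean $h$. Counting particles as above and applying the strong law to the arrows shows that the limit solves the same equation. Since $G_V(x,\cdot)$ is the least nonnegative solution, the limit equals $G_V(x,\cdot)$.
\end{proof}

\subsection{Turning a site into a sink}

Let $\omega$ be sampled from a state $\mu$ on $V$, and add a particle at $z\in V$. While $z$ is unstable, topple it once and then stabilize $V\setminus\{z\}$. For $0\leq k<a_z(z)$, consider the moment just before the $(k+1)$th toppling of $z$. Let $\omega_k$ be the pair consisting of the recurrent point on $V\setminus\{z\}$ and the stack at $z$ at that moment. The pair does not record the number of particles at $z$.

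\begin{lemma}\label{lem:port}
There is a state $\mu^z$ on $V\setminus\{z\}$ such that the measure $\nu(f)=\E\sum_{k<a_z(z)}f(\omega_k)$ equals $G_V(z,z)$ times the product of $\mu^z$ and the law of an i.i.d.\ stack. Moreover, the law of the stack at $z$ under $\mu$ is at most $2G(0,0)$ times that of an i.i.d.\ stack.
\end{lemma}
\begin{proof}
The total mass of $\nu$ is $G_V(z,z)$ by Lemma~\ref{lem:dhar}. Complete a pair to a point on $V$ by placing $\ell$ particles at $z$. Let $\tau(\ell)$ be the value at $z$ of the least stabilizing odometer of this point. The function $\tau$ is nondecreasing.

Suppose the pair is $\omega_k$ and $\ell+1$ particles are actually present at $z$. The completions for $\ell$ and $\ell+1$ lie in the orbits of $\omega$ and $T_z\omega$, so $\tau(\ell)=-k\leq0<\tau(\ell+1)$. Conversely, suppose $\tau(\ell)\leq0<\tau(\ell+1)$. Let $\omega$ be the recurrent point in the orbit given by $\ell$, and let $k=-\tau(\ell)$. Then $k<a_z(z)$, and the pair equals $\omega_k$ because an orbit on $V\setminus\{z\}$ has only one recurrent point. There is at most one such $\ell$, so the map $(\omega,k)\mapsto\omega_k$ is injective.

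Let $\Phi$ be one of the following bijections on pairs: $T_x$ acting on the first coordinate, or the shift of the stack. Shifting the stack amounts to toppling $z$ and deleting the particle it sends. Hence the completions of $\Phi(\omega_k)$ lie in the orbits of $T_z^iS\omega$ for $i\in\ZZ$, where $S$ is $T_x$, or $T_y^{-1}$ for a neighbor $y$ of $z$, or the identity. By Lemma~\ref{lem:dhar} and (S3), the corresponding values of $\tau$ are almost surely finite and tend to $\pm\infty$ as $i\to\pm\infty$. It follows that $\Phi(\omega_k)=(T_z^iS\omega)_{k'}$ for some integers $i$ and $k'$. Thus $\Phi$ is injective and is given by a measure-preserving map on each of countably many pieces. It therefore preserves $\nu$.

Producing $\omega_k$ reads no entry beyond the current position of any stack, so (S2) holds for $\nu$, including at $z$. By shift invariance, every finite window of the stack at $z$ is then i.i.d.\ and independent of the first coordinate. Let $\mu^z$ be the normalized first marginal of $\nu$. It satisfies (S1)--(S3). The avalanche of $L\delta_x$ on $V\setminus\{z\}$ from $\omega_k$ is at most $a_{L\delta_x}(\omega)+a_z(T_x^L\omega)$. Dividing by $L$ and applying Lemma~\ref{lem:dhar} and the ergodic theorem gives (S4).

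For the last claim, suppose $a_z(z)=0$. Then $T_z\omega$ has the same stacks as $\omega$ and has a particle at $z$, so it satisfies $a_z(z)\geq1$. Hence the stack at $z$ is always that of $\omega_0$ or of $(T_z\omega)_0$.
\end{proof}

\subsection{Spines}

We now run an avalanche in \emph{depth-first order}, keeping track of a self-avoiding path that starts as the site where the particle was added. If the last site of the path is stable, delete it from the path. Otherwise topple it. If the emitted particle lands in $V$ at a site not on the path, append that site to the path. The \emph{spine} of a toppling is the path $\gamma=(x_1,\dots,x_n)$ at the moment when $x_n$ is about to topple.

At that moment, $V\setminus\gamma$ carries a recurrent point. We read the stack at $x_n$ from its current position. For $j<n$, we read the stack at $x_j$ from its position just before its latest toppling, so that $\xi_{x_j}(1)=x_{j+1}$. Put
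\[
V_j=V\setminus\{x_1,\dots,x_{j-1}\},\qquad p_V(\gamma)=(2d)^{1-n}\prod_{j=1}^nG_{V_j}(x_j,x_j).
\]
Give each step of a walk the weight $1/2d$. Then $p_V(\gamma)$ is the total weight of the walks in $V$ whose loop erasure is $\gamma$ \cite[Section~9.5]{Law}. In particular, the weights of the paths from $x$ to $y$ sum to $G_V(x,y)$.

\begin{lemma}[Spine lemma]\label{lem:spine}
Let $\mu$ be a state on $V$, and add a particle at $x_1$. For each $\gamma$ there is a state $\mu^\gamma$ on $V\setminus\gamma$ such that for all $f\geq0$,
\[
\E\sum_{\text{topplings with spine }\gamma}f(\text{point on $V\setminus\gamma$, stacks on $\gamma$})=p_V(\gamma)\,\E f.
\]
On the right, the point has law $\mu^\gamma$. The stacks are independent of it and are i.i.d., conditioned on $\xi_{x_j}(1)=x_{j+1}$ for $j<n$.
\end{lemma}
\begin{proof}
The case $n=1$ is Lemma~\ref{lem:port}. Under the measure of that lemma, $x_1$ sends its particle to $x_2$ with probability $1/2d$, independently of the point on $V_2$. What follows is the depth-first avalanche at $x_2$ in the state $\mu^{x_1}$. Now use induction.
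\end{proof}

\section{Avalanches}\label{sec:finite}

\subsection{Finiteness}

\begin{prop}\label{prop:finite}
In every state, every avalanche is almost surely finite.
\end{prop}

The idea is that a long spine must release many further particles. A deep avalanche is then too large to occur often.

\begin{proof}
Fix $x\in V$ and $\epsilon>0$. Let $\Gamma_n$ be the set of self-avoiding paths from $x$ in $V$ with at least $n$ and fewer than $2n$ vertices.

\emph{Step 1: the shape of the spine.} We claim that $\sum_{\gamma\in\Gamma_n}p_V(\gamma)\leq Cn$. We also claim that for some $\Lambda=\Lambda(\epsilon)$, the paths in $\Gamma_n$ that violate
\begin{equation}\label{eq:good}
\gamma\subseteq B(x,\Lambda\sqrt n),\qquad\sum_{u,v\in\gamma}G(u,v)\leq\Lambda n
\end{equation}
have total weight at most $\epsilon n$.

The weight of a set of paths is at most the expected number of times $t$ at which the loop erasure of $X[0,t]$ lies in the set. Let $\ell$ be the last visit of $X$ to the $2n$th vertex of the loop erasure of the entire walk. Only times $t<\ell$ contribute. Given the loop erasure, the loop erased at each vertex is chosen in proportion to its weight among the loops that avoid the earlier vertices. Its length therefore has second moment at most $\sum_tt^2P^t(0,0)<\infty$. Hence $\E\ell^2\leq Cn^2$ (compare \cite{BHJ}), and the times $t>\Lambda'n$ contribute at most $Cn/\Lambda'$. For the remaining times, apply Doob's inequality to $X$ and Markov's inequality to $\sum_{s,t\leq\Lambda'n}G(X_s,X_t)$, which has mean at most $C\Lambda'n$. This proves both claims.

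\emph{Step 2: particles that must leave the spine.} Let $\gamma$ satisfy \eqref{eq:good}. By the variational formula for capacity, $\gamma$ has capacity at least $n/\Lambda$, and hence so does $\gamma\cup V^c$. Since $V^c$ is finite, for large $n$ at least $n/3\Lambda$ sites $u\in\gamma$ have a neighbor $y(u)$ from which random walk stays in $V\setminus\gamma$ forever with probability at least $1/4\Lambda$.

Work under the law in Lemma~\ref{lem:spine}. Each such $u$ independently satisfies
\[
m_u(0)=1,\qquad m_u(1)=0,\qquad\xi_u(2)=y(u)
\]
with probability $q(1-q)/2d$. The first condition means that $u$ held at least two particles when it toppled. By the other two, it must later send a particle to $y(u)$. So with probability $1-o(1)$, the avalanche later sends particles to sites $y_1,\dots,y_m$, where $m\geq c_\Lambda n$. These sites are independent of the point on $V\setminus\gamma$, and $\sum_{j,l}G(y_j,y_l)\leq C\Lambda n$.

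\emph{Step 3: these particles cause many topplings.} In the state $\mu^\gamma$, let $\zeta_y$ be the number of topplings in the avalanche at $y$, truncated at $M$. It is determined by the sites of $B(y,M)$, and at least $\zeta_y$ topplings occur in that box. Set
\[
Y_j=\zeta_{y_j}\circ T_{y_1}\cdots T_{y_{j-1}},\qquad Y=\frac1m\sum_{j=1}^mY_j.
\]
We claim that for all $a,\delta>0$ there is an $M$ such that $\P[Y\leq a]\leq\delta$ for large $n$, uniformly in $\gamma$ and the $y_j$.

Add $L$ particles at $y_j$, and move each in turn along the arrows until it is alone or leaves $V\setminus\gamma$. These topplings are legal, and the particles follow independent random walks. With probability tending to one as $L\to\infty$, at least $L/8\Lambda$ of the walks never leave $V\setminus\gamma$. Those particles cannot stop at the same site, so at least $c_\Lambda L^{1+1/d}$ topplings occur. Taking $L$ large and $M=L^2$, we obtain for every $j$
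\begin{equation}\label{eq:idla}
\P\Bigl[\frac1L\sum_{i<L}Y_j\circ T_{y_j}^i\geq a+2\Bigr]\geq1-\frac{\delta}{2(a+2)}.
\end{equation}
For $i<L$, Lemma~\ref{lem:dhar} shows that composing with $T_{y_j}^i$ changes $Y_l$ with probability at most $C_LG(y_j,y_l)$. Hence $\E|Y\circ T_{y_j}^i-Y|$, averaged over $j$, tends to zero as $n\to\infty$.

Let $\chi\colon[0,\infty)\to[0,1]$ be Lipschitz, equal to $1$ on $[0,a]$ and to $0$ beyond $a+1$. By (S3) and \eqref{eq:idla},
\[
(a+1)\E\chi(Y)\geq\E[\chi(Y)Y]=\frac1{mL}\sum_{j}\sum_{i<L}\E[\chi(Y)\,Y_j\circ T_{y_j}^i]+o(1)\geq(a+2)\E\chi(Y)-\frac\delta2+o(1).
\]
This proves the claim.

\emph{Step 4: conclusion.} Let $S$ count the topplings in $B(x,2\Lambda\sqrt n)$ in the original avalanche. By Lemma~\ref{lem:dhar}, $\E S\leq C\Lambda^2n$. For a spine as in Step~2, monotonicity gives $S\geq mY$. Only finitely many topplings have spines of bounded length, so an infinite avalanche has at least $n$ topplings with spine in $\Gamma_n$. Therefore
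\[
\P[\text{infinite}]\leq\P[S>\Lambda^2n/\epsilon]+\frac1n\E\bigl[\#\{\text{topplings with spine in }\Gamma_n\};\,S\leq\Lambda^2n/\epsilon\bigr].
\]
Apply Lemma~\ref{lem:spine} and Step~3 with $a=\Lambda^2/(\epsilon c_\Lambda)$ and $\delta=\epsilon$. The right side is at most $C\epsilon+o(1)$, and $\epsilon$ is arbitrary.
\end{proof}

\subsection{Two avalanches rarely meet}

For a finite configuration $\sigma$ on $\ZZ^d$, let $\A_\sigma$ be the set of sites that receive a particle when $\sigma$ is added and $V$ is stabilized. This set includes the support of $\sigma$ and may include sites outside $V$. Write $\sigma G(y)=\sum_x\sigma(x)G(x,y)$.

\begin{lemma}\label{lem:bk}
In any state, if $\A_\sigma$ and $\A_{\sigma'}$ are computed from the same point, then
\[
\P[\A_\sigma\cap\A_{\sigma'}\neq\varnothing]\leq\sum_y\sigma G(y)\,\sigma'G(y).
\]
\end{lemma}
\begin{proof}
By Lemma~\ref{lem:dhar}, in every state the expected number of particles received by $y$ when $\sigma'$ is added is at most $\sigma'G(y)$.

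Add the particles of $\sigma$ one at a time, running each avalanche in depth-first order. Consider the first time a particle arrives at a site $y\in\A_{\sigma'}$. Suppose it arrives by a toppling with spine $\gamma$. No site of $\A_{\sigma'}$ has been touched, so the avalanche of $\sigma'$ can still be performed in the current point on $V\setminus\gamma$, and it reaches $y$. Under $\mu^\gamma$ this has probability at most $\sigma'G(y)$. The same bound holds if the particle was added directly at $y$. By Lemma~\ref{lem:spine}, the total weight of all these arrivals at $y$ is at most $\sigma G(y)$.
\end{proof}

\section{The particles waiting on a spine}\label{sec:wire}

Fix a state on $V$, a spine $\gamma=(x_1,\dots,x_n)$, and a neighbor $b\in V\setminus\gamma$ of $x_n$. We work under the law in Lemma~\ref{lem:spine}, further conditioned on $\xi_{x_n}(1)=b$. Let $\omega\sim\mu^\gamma$ be the point on $V\setminus\gamma$, and let $T=T_b$ act on $\omega$ alone. Let $H_j\geq0$ be the number of particles at $x_j$, not counting the one about to jump to $b$. We will show that $H_j$ is a function of $\omega$ and the stacks on $\gamma$, and that far from $b$ it is rarely changed by $T$.

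\subsection{A formula for the waiting particles}

Given $w\colon\gamma\to\NN$, untopple each $x\in\gamma$ exactly $w(x)$ times. This removes some configuration $\sigma$ from $V\setminus\gamma$. Then pass from $\omega$ to $T^{-\sigma}\omega$, which untopples finitely many sites of $V\setminus\gamma$. Extend $w$ to $\ZZ^d$ by recording these untopplings, with $w=0$ off $V$. The extension is nondecreasing in $w|_\gamma$.

Let $n_{y\to x}(i)$ count the arrows to $x$ among $\xi_y(0),\dots,\xi_y(1-i)$, and put
\[
r(x,w)=\sum_yn_{y\to x}(w(y)).
\]
The untopplings change the number of particles at $x$ by $w(x)-r(x,w)$. Call $w$ \emph{admissible} if
\begin{equation}\label{eq:adm}
w(x)\leq1+r(x,w)\qquad\text{for all }x.
\end{equation}

\begin{lemma}\label{lem:formula}
The number $H_j$ is the largest integer $h$ for which some $w\colon\gamma\to\NN$ vanishing on $x_1,\dots,x_{j-1}$ satisfies
\begin{equation}\label{eq:formula}
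\begin{aligned}
h+w(x_j)-r(x_j,w)&\leq m_{x_j}(-w(x_j)),\\
H_l+w(x_l)-r(x_l,w)&\leq m_{x_l}(-w(x_l))\qquad\text{for all }l>j.
\end{aligned}
\end{equation}
Any $w$ attaining the maximum is admissible.
\end{lemma}
\begin{proof}
Let $\omega'$ be the point on $V_j$ formed by $\omega$, the recorded stacks, and the counts $H_l$ for $l\geq j$. Let $\omega''$ be the recurrent point on $V_j$ just before $x_j$ was last appended to the path. Start from $\omega''+\delta_{x_j}$ and perform the topplings that have occurred since, omitting the latest one at each of $x_j,\dots,x_{n-1}$. The result is $\omega'+\delta_{x_j}$. So $\omega''$ is a stable untoppling of $\omega'$, which shows that $h=H_j$ is feasible.

The avalanche of $\delta_{x_j}$ from $\omega''$ uses the recorded arrow $\xi_{x_j}(1)$. Hence every stabilizing odometer of $\omega'+\delta_{x_j}$ is positive at $x_j$, and no larger $h$ is feasible. Finally, \eqref{eq:adm} holds because all counts are nonnegative before the untoppling and at most one afterward at the sites that are untoppled.
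\end{proof}

This recursion determines $H_n,H_{n-1},\dots,H_1$ from $\omega$ and the stacks. Since $T$ preserves the law, $H_j\circ T$ is also defined almost surely.

\subsection{A bound on untopplings}

A \emph{wire} of length $k$ is a set $W$ of $k$ consecutive vertices of $\gamma$ that lie on a line and include neither $x_1$ nor $x_n$. It is \emph{forced to depth $K$} if, for each $x_l\in W$, the arrows $\xi_{x_l}(0),\dots,\xi_{x_l}(1-K)$ all point to $x_{l-1}$.

\begin{lemma}\label{lem:barrier}
Let $o\in\gamma$, let $N$ be an integer exceeding a large constant $N_0$, and put $\wt x=N+|x-o|$. Suppose that
\begin{equation}\label{eq:mass}
|\gamma\cap B(x,\rho)|\leq\wt x\rho^4\qquad\text{for all $x$ and all $\rho\geq1$.}
\end{equation}
Let $t\geq N^8$ be an integer. With probability at least $1-Ct^{-d/10}$, every admissible $w$ satisfies $w(x)\leq t\wt x$ for all $x$ within distance one of $\gamma$. The same holds conditionally on a given wire $W\ni o$ of length $k\leq N$ being forced to any given depth $K$.
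\end{lemma}
\begin{proof}
We treat the conditioned case. The other is the same with $W=\varnothing$. The plan is to show that the bound $w\leq t\wt\cdot$ on $\gamma$ improves itself by a factor of two. Let $\bar w$ be the extension of the function $t\wt\cdot$ on $\gamma$. Given the stacks on $\gamma$, the point $T^{-\sigma}\omega$ has law $\mu^\gamma$. So Lemma~\ref{lem:dhar} gives
\begin{equation}\label{eq:wbar}
\E\bar w(y)\leq C\sum_{u\in\gamma}t\wt uG(u,y).
\end{equation}

Fix $x$ within distance one of $\gamma$, and put $s=\lceil(t\wt x)^{1/4}\rceil$ and $\delta=1/10s$. Note that $k^2\leq s^{8/9}$. If $W$ does not meet $B(x,s)$, it plays no role and we replace it by $\varnothing$. Consider these events:
\begin{enumerate}[(i)]
\item For all $y\in V\cap B(x,4s)$ outside $W$, all $y'$, and all $i$, we have $n_{y\to y'}(i)\leq(1+\delta)i/2d+s^2$.
\item At each site of $W$ and for all $i$, at least $i/2-s^2$ of the first $i$ arrows below the forced ones point off $W$.
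\item $P^s\bar w(y)\leq s^3$ for $y=x$ and for all $y$ adjacent to $W$.
\end{enumerate}
By the last claim of Lemma~\ref{lem:port}, applied to $\mu^\gamma$, and an exponential martingale bound, (i) or (ii) fails with probability at most $Cs^de^{-cs}$. For $y\in B(x,4s)$ we have $t\wt u\leq Cs^5(1+|u-y|)$ and $\wt y\leq Cs^4$. Hence \eqref{eq:mass} and \eqref{eq:wbar} give
\[
\E P^s\bar w(y)\leq C\sum_{u\in\gamma}t\wt u(s+|u-y|^2)^{1-d/2}\leq Cs^{9+(7-d)/2}.
\]
By Markov's inequality, (i)--(iii) all hold except with probability $C(t\wt x)^{(21-d)/8}$.

Assume (i)--(iii), and let $w\leq\bar w$ be admissible. Put $e(y)=\sum_{y'\in W}n_{y'\to y}(w(y'))$ for $y\notin W$. By \eqref{eq:adm} and (i), for $y\in B(x,4s-1)\setminus W$,
\[
w(y)\leq Cs^2+(1+\delta)\sum_{y'\notin W}P(y,y')w(y')+e(y).
\]
Iterate this $s$ times and use (iii). If $y\notin W$ is equal to $x$ or adjacent to $W$, we get
\begin{equation}\label{eq:iter}
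w(y)\leq Cs^3+(1+\delta)^s\sum_{y'}G_{W^c}(y,y')e(y').
\end{equation}

Let $Q_{\rm out}=\sum_ye(y)$, and let $Q_{\rm in}$ count the untoppled arrows that point into $W$ from outside it. Summing \eqref{eq:adm} over $W$ gives $Q_{\rm out}\leq Q_{\rm in}+k$. A walk started off a line hits that line with probability less than $1/2$, so a walk started off $W$ hits $W$ with probability at most $2/3$. Since $(1+\delta)^{s+1}\leq6/5$, it follows from (i) and \eqref{eq:iter} that
\[
Q_{\rm in}\leq Cks^2+(1+\delta)\sum_{y\notin W}w(y)P(y,W)\leq Cks^3+\tfrac45Q_{\rm out}.
\]
Thus $Q_{\rm in}$ and $Q_{\rm out}$ are at most $Cks^3$. This bounds $w(x)$ by \eqref{eq:iter} when $x\notin W$.

For $x_l\in W$, event (ii) gives $(w(x_l)-K)^+\leq2(Q_{\rm out}+s^2)$. Forced arrows point backward along $\gamma$, so \eqref{eq:adm} yields
\[
w(x_l)\leq1+Q_{\rm in}+2(Q_{\rm out}+s^2)+w(x_{l+1})\1\{x_{l+1}\in W\}.
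\]
Hence $w\leq Ck^2s^3$ on $W$. In every case $w(x)\leq Cs^{35/9}\leq t\wt x/2$, provided that $N_0$ is large.

By \eqref{eq:mass}, the failure probabilities for all $x$ and all of $t,2t,4t,\dots$ sum to at most $Ct^{-d/10}$. Suppose that none of these events fails. An admissible $w$ is at most $2^it\wt\cdot$ on $\gamma$ for some $i$, and the improvement above lets us reduce $i$ to zero. One more application gives the bound at the neighbors of $\gamma$.
\end{proof}

By Lemma~\ref{lem:formula}, $H_j\leq1+\sum_{y\sim x_j}w(y)$ for some admissible $w$. So if \eqref{eq:mass} holds with $o=x_j$, then without conditioning
\begin{equation}\label{eq:moment}
(\E H_j^2)^{1/2}\leq CN^9.
\end{equation}

\subsection{Wires}

\begin{lemma}[Wire lemma]\label{lem:wire}
Let $W\ni o$ be a wire of length $k>N_0$, and let $U$ and $D$ be the parts of $\gamma$ before and after it. Suppose that \eqref{eq:mass} holds with $N=k$ and that
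\begin{equation}\label{eq:apart}
\sum_{u\in U,\,v\in D}\wt u\wt v(1+|u-v|)^{4-d}\leq k^{-d/2}.
\end{equation}
Condition on $W$ being forced to depth $K=2k^9$. Then, with probability at least $1-Ck^{-d/3}$, we have $H_j\circ T=H_j$ for all $x_j\in U$.
\end{lemma}
\begin{proof}
Let $t=k^8$. Apply Lemma~\ref{lem:barrier} to both $\omega$ and $T\omega$. Except with probability $Ck^{-4d/5}$, we may restrict the maximum in \eqref{eq:formula} to $w\leq t\wt\cdot$ for both points. On $W$, such a $w$ undoes only forced arrows.

Let $\sigma_U$ be the configuration of particles sent by the last $t\wt u$ arrows at the sites $u\in U$, and define $\sigma_D$ likewise. Let $\omega^-=T^{-\sigma_U-\sigma_D}\omega$, ignoring particles outside $V\setminus\gamma$. Given the stacks on $\gamma$, the point $\omega^-$ has law $\mu^\gamma$. Starting from $\omega^-$, form the sets
\[
\A_{\sigma_U+\1_U}\qquad\text{and}\qquad\A_{\sigma_D+\1_D+\delta_b}.
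\]
By Lemma~\ref{lem:bk} and \eqref{eq:apart}, they are disjoint except with probability $Ct^2k^{-d/2}\leq Ck^{-d/3}$.

Suppose they are disjoint. Then the avalanche from $\omega^-$ of part of $\sigma_U$ together with part of $\sigma_D+\delta_b$ is the sum of the two separate avalanches. So for $x\in\gamma$ and $w\leq t\wt\cdot$ we can write
\[
r(x,w)=r_U(x,w|_U)+r_W(x,w|_W)+r_D(x,w|_D).
\]
Here $r_U$ and $r_W$ vanish on $D$, and $r_D$ vanishes on $U$. Replacing $\omega$ by $T\omega$ changes only $r_D$.

The constraints in \eqref{eq:formula} at the sites of $D$ thus involve only $w|_D$. Their solutions form a nonempty finite set that is closed under pointwise maximum, so there is a largest solution $w^*$. When $x_j\in U\cup W$, it is optimal to take $w|_D=w^*$, since $r_D$ is nondecreasing. The numbers $H_j-r_D(x_j,w^*)$ for $x_j\in U\cup W$ therefore satisfy a recursion that involves only $r_U$, $r_W$, and the marks on $\gamma$. They are the same for $\omega$ and $T\omega$. Since $r_D$ vanishes on $U$, the lemma follows.
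\end{proof}

\subsection{Most spines contain a wire}

Fix a finite set $A$, and let $R$ be large in terms of $A$. Suppose that $B_R\subseteq V$ and that $z\in V$ has $|z|=R+1$. Consider the pairs $(\gamma,b)$ in which $\gamma$ is a path from $z$ in $V\setminus A$ and $b\in A$ is adjacent to its last vertex. Give such a pair the weight $p(\gamma,b)=p_V(\gamma)/2d$. The total weight is at most $G_V(z,A)=\sum_{b\in A}G_V(z,b)$.

\begin{prop}\label{prop:decouple}
In any state on $V$, the sum $\sum_{\gamma,b}p(\gamma,b)\sum_jG(x_j,z)\E H_j$ is finite, and
\[
\sum_{\gamma,b}p(\gamma,b)\sum_jG(x_j,z)\,\E|H_j\circ T-H_j|\leq C\,\frac{G_V(z,A)}{(\log R)^2}+C|A|R^{-2d}.
\]
\end{prop}
\begin{proof}
Fix $b$. Let $\Q$ be the measure on walks from $b$ to $z$ in $V$ that gives each step weight $1/2d$. Its total mass is $g=G_V(b,z)$. Deleting the first vertex of a walk, reversing it, and erasing loops gives a path $\gamma$. Restricted to $\gamma\cap A=\varnothing$, the image of $\Q$ is $p(\cdot,b)$.

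The function $G_V(\cdot,z)$ is harmonic on $B_R$. By the Harnack inequality,
\begin{equation}\label{eq:harnack}
\Q[E]\leq Cg\,\P[E]
\end{equation}
whenever $E$ is determined by the walk up to a stopping time at which it lies in $B_{R/2}$. Here $\P$ is the law of simple random walk from $b$.

\emph{Step 1: moments.} Let $N>N_0$ be the least integer such that the walk visits at most $(N+|x|/R)\rho^3$ sites of every box $B(x,\rho)$ with $\rho\geq1$. By \eqref{eq:occupation} and a union bound, $\Q[N>t]\leq CR^de^{-ct}$. Condition \eqref{eq:mass} holds at $o=x_j$ with parameter $\lceil N+|x_j|/R\rceil$. So \eqref{eq:moment} shows that, given the walk,
\begin{equation}\label{eq:Z}
\Bigl\|\sum_jG(x_j,z)(H_j+H_j\circ T)\Bigr\|_2\leq C\sum_jG(x_j,z)(N+|x_j-z|)^9\leq CN^{10}.
\end{equation}
This proves the finiteness claim. It also shows that walks with $N>(\log R)^2$ contribute at most $CR^{-2d}$. From now on we discard those walks.

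\emph{Step 2: candidate wires.} Put
\[
k=\lfloor(\log R)^{1/11}\rfloor,\quad K=2k^9,\quad\alpha=(2d)^{-3k},\quad\beta=(2d)^{-kK},\quad M=\lceil k/\alpha\beta\rceil.
\]
Then $3kM+1\leq\sqrt R$ for large $R$. After the first step of the walk, divide the next $3kM$ steps into $M$ blocks of length $3k$. Call a block \emph{straight} if all its steps are in the positive first coordinate direction.

For a straight block, let $W$ be its middle $k$ vertices and choose $o\in W$. Let $D'$ and $U'$ be the sets of sites visited before and after $W$. Call the block \emph{regular} if
\begin{enumerate}[(a)]
\item the range of the walk satisfies \eqref{eq:mass} with parameter $k$;
\item neither $U'$ nor $D'$ meets $W$;
\item the sets $U'$ and $D'$ satisfy \eqref{eq:apart}.
\end{enumerate}
Condition (c) forces $U'$ and $D'$ to be disjoint. So for a regular block, $W$ survives the loop erasure and satisfies the hypotheses of Lemma~\ref{lem:wire}.

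We claim that a given block is straight but not regular with $\Q$-measure at most $Cg\alpha k^{-d/3}$. Under $\P$, conditionally on straightness, the past and future are independent random walks from the two ends of the block. We use \eqref{eq:harnack} to transfer estimates from $\P$ to $\Q$.

For (a), first consider boxes contained in $B_{R/2}$. By \eqref{eq:occupation}, one of them violates the bound with conditional probability at most $Ce^{-ck}$. Every other box has $\rho\geq R/8$ or $|x-o|\geq R/8$, and then the bound follows from $N\leq(\log R)^2$. Condition (b) fails with conditional probability at most $Ck^{3-d}$.

For (c), the terms with $u\notin B_{R/2}$ sum to at most $R^{10-d}$, because $N\leq(\log R)^2$ and $|D'|\leq\sqrt R$. The other terms have conditional mean at most
\[
Ck^4\max_{|y-y'|\geq k}\sum_{u,v}(1+|y-u|)^{3-d}(1+|u-v|)^{4-d}(1+|v-y'|)^{3-d}\leq Ck^{14-d}.
\]
Here $y$ and $y'$ range over the two outer thirds of the block. Markov's inequality now proves the claim.

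\emph{Step 3: one of them works.} By \eqref{eq:harnack}, there are fewer than $M\alpha/2$ straight blocks with measure at most $Cge^{-ck}$. By Step~2, more than $M\alpha/4$ blocks are straight but not regular with measure at most $Cgk^{-d/3}$. The wires of regular blocks are disjoint, so they are independently forced to depth $K$ with probability $\beta$. If there are at least $M\alpha/4$ of them, then none is forced with probability at most $e^{-k/4}$.

By Lemma~\ref{lem:wire}, the measure of the event that some regular forced wire violates the conclusion of that lemma is at most $CgM\alpha\beta k^{-d/3}\leq Cgk^{1-d/3}$. So outside an event of measure $Cgk^{-d/4}$, we have $H_j\circ T=H_j$ except for at most $\sqrt R$ vertices $x_j$, all of which lie in $B(b,\sqrt R)$.

Those vertices have $G(x_j,z)\leq CR^{2-d}$, and by \eqref{eq:moment} they contribute at most $Cg/R$. By \eqref{eq:Z} and the Cauchy--Schwarz inequality, the exceptional event contributes at most
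\[
Cg(\log R)^{20}k^{-d/8}\leq Cg(\log R)^{20-d/88}\leq Cg(\log R)^{-2}.
\]
The last inequality is where we use $d\geq2000$. Summing over $b$ finishes the proof.
\end{proof}

\section{Establishing universality}\label{sec:universal}

In this section, $\varphi$ is a function of $\eta|_A$ with $|\varphi|\leq1$. Constants may depend on $A$, but not on the state.

\subsection{One distant sink}

\begin{prop}\label{prop:sink}
Let $\mu$ be a state on $V\supseteq B_R$, where $R$ is large, and let $z\in V$ satisfy $|z|=R+1$. Then
\[
|\mu^z(\varphi)-\mu(\varphi)|\leq C\,\frac{G_V(z,A)}{(\log R)^2}+CR^{-2d}.
\]
\end{prop}
\begin{proof}
For $L>R$, define
\[
g=G_{V\cap B_L}(\cdot,z),\qquad h=\1_{V\setminus B_L}\,Pg,\qquad F=\sum_xg(x)\eta(x).
\]
Toppling $x$ changes $F$ by $g(\xi_x(1))-g(x)$, which has mean $h(x)-\1\{x=z\}$. Also,
\begin{equation}\label{eq:h}
\sum_yG_V(x,y)h(y)=G_V(x,z)-g(x),
\end{equation}
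which tends to zero as $L\to\infty$.

Add a particle at $z$ and run the avalanche in depth-first order, with one change. When a toppling with spine $\gamma$ sends a particle into $A$, stabilize $V\setminus\gamma$ at once, and count the toppling and this stabilization as a single step. Call such a step an \emph{entry}. Spines then avoid $A$, and $\varphi$ changes only at entries. Let $\varphi_i$ and $F_i$ be the values after step $i$, counting the addition of the particle as a step. Since $T_z$ preserves $\mu$,
\[
0=\E\sum_i(\varphi_iF_i-\varphi_{i-1}F_{i-1})=\E\sum_i\varphi_{i-1}(F_i-F_{i-1})+\E\sum_iF_i(\varphi_i-\varphi_{i-1}).
\]
Both sums converge absolutely in mean. For the first, this follows from Lemma~\ref{lem:dhar}. For the second, it follows from the finiteness claim in Proposition~\ref{prop:decouple} and the bound on $\Delta$ below.

In the first sum, (S2) lets us replace the change in $F$ at each toppling by its mean. The addition contributes $g(z)\mu(\varphi)$. The topplings at $z$ contribute $-G_V(z,z)\mu^z(\varphi)$ by Lemma~\ref{lem:port}. The terms involving $h$ vanish as $L\to\infty$ by \eqref{eq:h}. Applying Lemma~\ref{lem:spine} to the second sum, we obtain
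\begin{equation}\label{eq:identity}
G_V(z,z)\bigl(\mu^z(\varphi)-\mu(\varphi)\bigr)=\lim_{L\to\infty}\sum_{\gamma,b}p(\gamma,b)\,\E\bigl[(\tilde F+\Delta)(\varphi\circ T-\varphi)\bigr].
\end{equation}
Here $T=T_b$ as in Section~\ref{sec:wire}, and
\[
\tilde F=\sum_{x\in V\setminus\gamma}g(x)\eta(x)+\sum_jg(x_j)H_j.
\]
The term $\Delta$ is the change in $F$ caused by adding a particle at $b$ and stabilizing $V\setminus\gamma$, with particles that land on $\gamma$ kept there.

Since $z\in\gamma$ does not topple during that stabilization, $\Delta$ is the sum of $g(b)+\sum_yh(y)a_b(y)$ and the final value of a martingale started at zero. By \eqref{eq:h}, the first part is nonnegative with mean at most $G(b,z)$. The martingale has variance at most $C\sum_yG(b,y)G(y,z)^2\leq CR^{2-d}$. Thus $\E|\Delta|\leq CR^{1-d/2}$.

Let $\kappa\geq0$ be the contribution to $\Delta$ of the particles that land on $\gamma$. Under $T$, the first sum in $\tilde F$ changes by $\Delta-\kappa$. This change has mean zero, so $\E\kappa\leq\E|\Delta|$. Now sum by parts. Since $T$ preserves the law,
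\[
\bigl|\E[\tilde F(\varphi\circ T-\varphi)]\bigr|=\bigl|\E[(\tilde F-\tilde F\circ T)\,\varphi\circ T]\bigr|\leq2\E|\Delta|+\sum_jG(x_j,z)\E|H_j\circ T-H_j|.
\]
Insert this in \eqref{eq:identity}, and use Proposition~\ref{prop:decouple} and $G_V(z,z)\geq1$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:main}}

\begin{prop}\label{prop:wall}
Every state $\mu$ on $\ZZ^d$ satisfies $|\mu(\varphi)-\pi_{B_R}(\varphi)|\leq C/\log R$ for large $R$.
\end{prop}
\begin{proof}
Order the sites of $S=\{z:|z|=R+1\}$ uniformly at random, and let $V(z)$ be $\ZZ^d$ with the sites preceding $z$ removed. Then $G_{V(z)}(b,z)$ is at most $G(0,0)$ times the probability that a walk from $b$ hits $z$ before any site preceding $z$. The $i$th distinct site of $S$ visited by the walk has this property with probability $1/i$. So some ordering satisfies
\[
\sum_{z\in S}G_{V(z)}(z,A)\leq C\log R.
\]
Turn the sites of $S$ into sinks in that order, using Lemma~\ref{lem:port}. By Proposition~\ref{prop:sink}, the expectation of $\varphi$ changes by at most $C/\log R$ in total.

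In the final state, $B_R$ is cut off from the other sites. By (S3), adding two particles at every site of $B_R$ and stabilizing does not change its law. After the addition we may legally topple each site once. This leaves at least one particle at every site and, by (S2), fresh instructions everywhere. Stabilizing such a configuration gives $\pi_{B_R}$ by the theorem of Levine and Liang \cite{LL}. So the law on $B_R$ is $\pi_{B_R}$.
\end{proof}

States on $\ZZ^d$ exist, by Lemma~\ref{lem:limit} with $\sigma_n=\1_{B_n}$. Proposition~\ref{prop:wall} therefore shows that $\pi_{B_R}$ converges locally to a measure $\pi$, and that $\eta$ has law $\pi$ in every state on $\ZZ^d$. Under \eqref{eq:hyp}, Lemma~\ref{lem:limit} then shows that the laws of $\Stab_{V_n}(\sigma_n)$ converge to $\pi$ along every free ultrafilter. Hence they converge to $\pi$. \qed

\subsection{Proofs of Corollary~\ref{cor:models} and Theorem~\ref{thm:props}}

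\subsubsection*{The three models}
For the driven-dissipative model, take $\sigma_n=\1_{V_n}$ and use \cite{LL}. In the point-source model, the origin topples at least $n-1$ times. By induction on the distance, the odometer at each site then tends to infinity in probability. Choose $V_n$ so large that no particle leaves it with probability at least $1-1/n$. In the fixed-energy model with $\rho>\critFE$, the system stays active \cite{RSZ}. By \cite[Theorem~2.7]{Rol}, this means that the finite-volume odometers tend to infinity almost surely at every site. So \eqref{eq:hyp} holds in all three cases.

\subsubsection*{Symmetry and avalanches}
To prove symmetry, apply Theorem~\ref{thm:main} to the images of the boxes $B_n$ under a symmetry of $\ZZ^d$. Next, consider the state obtained from $\sigma_n=\1_{B_n}$. In this state the current marks at empty sites are unread, so $T_x$ is the ARW operation of adding an active particle and stabilizing. The claims about avalanches now follow from Proposition~\ref{prop:finite} and (S3).

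\subsubsection*{Tail triviality}
Let $E$ be a tail event with $\pi(E)>0$. Choose cylinder events $E_n$ that depend only on sites outside $B_n$ and satisfy $\pi(E\triangle E_n)\to0$. Choose $V_n$ so large that $\pi_{V_n}$ is within $1/n$ of $\pi$ on the union of $B_n$ and the support of $E_n$. Construct the state of Lemma~\ref{lem:limit} from $\sigma_n=\1_{V_n}$, and condition it on the ultraproduct of the events $E_n$. Avalanches are finite, so this event is almost surely invariant under each $T_x$. The conditioned measure is therefore again a state. Its law of $\eta$ is $\pi(\cdot\mid E)$, so $\pi(\cdot\mid E)=\pi$. Hence $\pi(E)=1$.

\subsubsection*{The density}
Let $\rho_\pi$ be the density of $\pi$. Consider stabilizations on $B_n$ for which the probability of visiting $x$ tends to one as the distance from $x$ to $B_n^c$ grows, uniformly in $n$. Applying Theorem~\ref{thm:main} to translates shows that their expected final density tends to $\rho_\pi$. This applies to $\1_{B_n}$. It also applies to i.i.d.\ Poisson configurations with mean $\rho>\critFE$. Since no particles are created, $\rho_\pi\leq\critFE$.

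Now let $\sigma$ be i.i.d.\ Poisson with mean $\rho<\critFE$. By \cite[Theorem~2.11]{Rol}, the system would stay active if the expected number of particles leaving $B_n$ were not $o(n^d)$. So the expected final density on $B_n$ tends to $\rho$. By Lemma~\ref{lem:add}(a), it is at most the expected final density for $\sigma+\1_{B_n}$, whose stabilization has law $\pi_{B_n}$. Thus $\rho\leq\rho_\pi$, and we conclude that $\rho_\pi=\critFE$. \qed

\begin{thebibliography}{99}

\bibitem{AJ} S.~R. Athreya and A.~A. J\'arai, \emph{Infinite volume limit for the stationary distribution of Abelian sandpile models}, Comm. Math. Phys. \textbf{249} (2004).

\bibitem{BTW} P.~Bak, C.~Tang, and K.~Wiesenfeld, \emph{Self-organized criticality: an explanation of the $1/f$ noise}, Phys. Rev. Lett. \textbf{59} (1987).

\bibitem{BHJ} S.~Bhupatiraju, J.~Hanson, and A.~A. J\'arai, \emph{Inequalities for critical exponents in $d$-dimensional sandpiles}, Electron. J. Probab. \textbf{22} (2017).

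\bibitem{BL} B.~Bond and L.~Levine, \emph{Abelian networks III. The critical group}, J. Algebraic Combin. \textbf{43} (2016).

\bibitem{Dhar} D.~Dhar, \emph{Self-organized critical state of sandpile automaton models}, Phys. Rev. Lett. \textbf{64} (1990).

\bibitem{DMVZ} R.~Dickman, M.~A. Mu\~noz, A.~Vespignani, and S.~Zapperi, \emph{Paths to self-organized criticality}, Braz. J. Phys. \textbf{30} (2000).

\bibitem{FLW} A.~Fey, L.~Levine, and D.~B. Wilson, \emph{Approach to criticality in sandpiles}, Phys. Rev. E \textbf{82} (2010).

\bibitem{For} N.~Forien, \emph{A new proof of superadditivity and of the density conjecture for activated random walks on the line}, arXiv:2502.02579.

\bibitem{HJJ} C.~Hoffman, T.~Johnson, and M.~Junge, \emph{The density conjecture for activated random walk}, arXiv:2406.01731.

\bibitem{HJJ2} C.~Hoffman, T.~Johnson, and M.~Junge, \emph{The hockey-stick conjecture for activated random walk}, arXiv:2411.02541.

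\bibitem{HJJM} C.~Hoffman, T.~Johnson, M.~Junge, and J.~Meisel, \emph{Cutoff for activated random walk}, arXiv:2501.17938.

\bibitem{HRS} C.~Hoffman, J.~Richey, and H.~Son, \emph{Local density of activated random walk on $\ZZ$}, arXiv:2601.07816.

\bibitem{IKP} E.~V. Ivashkevich, D.~V. Ktitarev, and V.~B. Priezzhev, \emph{Waves of topplings in an Abelian sandpile}, Physica A \textbf{209} (1994).

\bibitem{JR} A.~A. J\'arai and F.~Redig, \emph{Infinite volume limit of the Abelian sandpile model in dimensions $d\geq3$}, Probab. Theory Related Fields \textbf{141} (2008).

\bibitem{JJM} T.~Johnson, M.~Junge, and J.~Meisel, \emph{Stationary activated random walk: regularity, heavy tails, and remixing}, arXiv:2609.31843.

\bibitem{Law} G.~F. Lawler and V.~Limic, \emph{Random Walk: A Modern Introduction}, Cambridge University Press, 2010.

\bibitem{LL} L.~Levine and F.~Liang, \emph{Exact sampling and fast mixing of activated random walk}, Electron. J. Probab. \textbf{29} (2024).

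\bibitem{LS} L.~Levine and V.~Silvestri, \emph{Universality conjectures for activated random walk}, Probab. Surv. \textbf{21} (2024).

\bibitem{Loeb} P.~A. Loeb, \emph{Conversion from nonstandard to standard measure spaces and applications in probability theory}, Trans. Amer. Math. Soc. \textbf{211} (1975).

\bibitem{Rol} L.~T. Rolla, \emph{Activated random walks on $\ZZ^d$}, Probab. Surv. \textbf{17} (2020).

\bibitem{RSZ} L.~T. Rolla, V.~Sidoravicius, and O.~Zindy, \emph{Universality and sharpness in activated random walks}, Ann. Henri Poincar\'e \textbf{20} (2019).

\bibitem{Wil} D.~B. Wilson, \emph{Generating random spanning trees more quickly than the cover time}, Proc. 28th ACM Symposium on Theory of Computing, 1996.

\end{thebibliography}

\end{document}
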